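\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amsthm,amssymb,esint}
\newcommand\Acal{\mathcal A}
\newcommand\Ccal{\mathcal C}
\newcommand\Ecal{\mathcal E}
\newcommand\Fcal{\mathcal F}
\newcommand\Kcal{\mathcal K}
\newcommand\Pcal{\mathcal P}
\newcommand\Rcal{\mathcal R}
\newcommand\Rbb{\mathbb R}
\newcommand\Qbb{\mathbb Q}
\newcommand\Zbb{\mathbb Z}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}
\renewcommand{\theenumi}{(\alph{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
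\numberwithin{equation}{section}

\title[Local gradients are minimal weak upper gradients]{Every closed local gradient is a minimal weak upper gradient up to a conformal factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46E36; Secondary 31C25, 30L10, 46E30, 28A80.}
\keywords{Newtonian space, minimal weak upper gradient, Banach function lattice, Dirichlet form, intrinsic metric, isometric embedding}

\begin{document}
\begin{abstract}
Axiomatically given gradients on a compact metrizable space are compared with minimal weak upper gradients. Every closed, sublinear and local gradient is shown to be the minimal weak upper gradient for a metric that induces the topology, up to a factor arbitrarily close to one in norm. Consequently, every strongly local regular Dirichlet form is, after a time change, the Newtonian energy of a measure on Hilbert space, and the self-similar $p$-energies on the Sierpi\'nski carpet are Newtonian energies. In the presence of a Poincar\'e inequality, the metric can be chosen geodesic and quasisymmetric to the original one. The factor cannot be taken bounded in general.
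\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
First-order analysis on non-smooth spaces has developed along two lines. One of them starts from a metric. Functions are controlled along curves by the upper gradients of Heinonen and Koskela \cite{HeiKos}, and the Newtonian spaces of Shanmugalingam \cite{Sha} replace the Sobolev spaces. Mal\'y \cite{Mal} proved that a function with an upper gradient in a quasi-Banach function lattice $X$ always has a minimal $X$-weak upper gradient $g_u$. For $X=L^p(\nu)$, one obtains the Newtonian (or Cheeger) energy
\[
  u\mapsto\int g_u^p\,d\nu .
\]
The other line starts from an energy or a gradient, which need not come from any metric. Dirichlet forms, elliptic operators with measurable coefficients, $p$-energies on fractals, and the axiomatic Sobolev spaces of Gol'dshtein and Troyanov \cite{GolTro} belong here.

Which gradients of the second kind are minimal weak upper gradients? The first class looks much smaller than the second. On the Sierpi\'nski carpet with its Euclidean metric and Hausdorff measure, all minimal weak upper gradients vanish, see Bj\"orn, Bj\"orn and Mal\'y \cite{BBM}. Yet the carpet carries a Brownian motion (Barlow and Bass \cite{BarBas}) and a non-trivial $p$-energy for each $p\in(1,\infty)$ (Murugan and Shimizu \cite{MurShi}). There are obstructions even in $\Rbb^n$, where Sturm \cite{Stu} showed that a uniformly elliptic operator is not determined by its intrinsic metric.

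Affirmative answers have been obtained under additional regularity. Koskela and Zhou \cite{KosZho} compared the energy density of a Dirichlet form with the slope in its intrinsic metric, assuming doubling and a Poincar\'e inequality. They proved equality for the Sierpi\'nski gasket with the Kusuoka measure, whose harmonic geometry had been developed by Kigami \cite{Kig}. Ambrosio, Gigli and Savar\'e \cite{AGS2} and Ambrosio, Erbar and Savar\'e \cite{AES} showed that a Dirichlet form is the Cheeger energy of its intrinsic metric exactly when it satisfies a condition called upper regularity, which fails in Sturm's examples. Hinz, Kelleher and Teplyaev \cite{HKT} changed the reference measure to obtain non-degenerate intrinsic metrics for general Dirichlet forms. Ryborz \cite{Ryb} has recently studied the Cheeger energy of Sobolev regular Riemannian metrics.

We prove that no regularity is needed once a conformal factor is allowed. Let $u\mapsto|Du|\in X$ be defined on a vector lattice of continuous functions on a compact metrizable space, where $X$ has absolutely continuous quasi-norm. Suppose that this map is sublinear, vanishes on level sets, and is closed. The main result, Theorem~\ref{thm:main}, provides a metric that induces the topology and a weight $w\ge1$, with $\|w-1\|_X$ as small as we wish, such that
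\[
  |Du|=w\,g_u .
\]
It also identifies the whole relaxed domain of $D$ with the functions that have upper gradients in the weighted lattice. The three hypotheses are necessary, so they characterize minimal weak upper gradients up to a weight. For $X=L^p(\mu)$, the weight is absorbed into the measure $d\nu=w^p\,d\mu$, and the two energies agree exactly.

It follows that every reflexive, regular and local $p$-energy is a Newtonian energy (Theorem~\ref{thm:energy}). For a strongly local regular Dirichlet form, the metric can be taken from an embedding into $\ell^2$, which is an analogue of Nash's embedding theorem for symmetric diffusions. On compact spaces with a doubling measure and a Poincar\'e inequality, every gradient comparable with the minimal weak upper gradient is realized by a quasisymmetrically equivalent geodesic metric, again with these two properties (Theorem~\ref{thm:PI}). This applies to Cheeger's gradients \cite{Che} and to all bounded measurable conformal structures on spheres.

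The metric is built one coordinate at a time. Each coordinate is a finely folded function, and it forces one given function to have nearly the prescribed slope on most of the space. The errors are paid for by the weight. The folding is modeled on Nash's corrugations \cite{Nas} and Alberti's Lusin theorem for gradients \cite{Alb}; see also Le Donne \cite{LeD} for path isometric embeddings of metric spaces. That the slopes do not become too small follows from density of Lipschitz functions in energy. This is due to Ambrosio, Gigli and Savar\'e \cite{AGS1}, and we adapt the proof by Eriksson-Bique \cite{Eri} to function lattices.

The paper is organized as follows. Section~\ref{sec:prelim} recalls function lattices and weak upper gradients. In Section~\ref{sec:local}, we define local gradients and give a criterion for a metric to realize one. The metric is constructed and the main theorem is proven in Section~\ref{sec:main}. Section~\ref{sec:energy} deals with Dirichlet forms and $p$-energies. Section~\ref{sec:PI} treats spaces with a Poincar\'e inequality and ends with an example in which the weight must be unbounded.

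\section{Preliminaries}
\label{sec:prelim}
Throughout, $\Pcal$ is a compact metrizable space and $\mu$ is the completion of a finite Borel measure that is positive on non-empty open sets. No metric is fixed. A metric is \emph{compatible} if it induces the topology of $\Pcal$. By compactness, this holds as soon as it is continuous on $\Pcal\times\Pcal$.

We let $X$ be a quasi-Banach function lattice over $(\Pcal,\mu)$ as in \cite[Section~2]{Mal}. Thus, $X$ consists of the measurable functions on which a continuous quasi-norm $\|\cdot\|_X$ is finite, and $|f|\le|g|$ a.e.\ implies $\|f\|_X\le\|g\|_X$. There is $c\ge1$ such that
\[
  \|f+g\|_X\le c(\|f\|_X+\|g\|_X)\quad\text{and}\quad
  \Bigl\|\sum_{n=1}^\infty f_n\Bigr\|_X\le\sum_{n=1}^\infty c^n\|f_n\|_X\quad\text{for }f_n\ge0.
\]
We assume in addition that $X$ contains the constants and that its quasi-norm is \emph{absolutely continuous}, i.e., $\|f_n\|_X\to0$ whenever $f_n\to0$ a.e.\ and $|f_n|\le f\in X$. The spaces $L^p$ with $0<p<\infty$ are examples. The cone of non-negative functions in $X$ is denoted by $X_+$.

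A \emph{weight} is a Borel function $w\in X$ with $1\le w<\infty$ everywhere. The lattice $X_w$ given by $\|g\|_{X_w}=\|wg\|_X$ satisfies all the above assumptions. If $X=L^p(\mu)$, then $X_w=L^p(w^p\,d\mu)$.

\begin{lem}
\label{lem:X}
The lattice $X$ has the following properties.
\begin{enumerate}
\item\label{it:ac} If $f\in X$, then $\|f\chi_E\|_X\to0$ as $\mu(E)\to0$.
\item\label{it:sep} $X$ is separable.
\item\label{it:VC} For every Borel $g\in X_+$ and $\eps>0$, there is a lower semicontinuous $g'\ge g$ with $\|g'-g\|_X\le\eps$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\mu(E_n)\le2^{-n}$, then $f\chi_{E_n}\to0$ a.e., which gives \ref{it:ac}. Simple functions are dense in $X$. By \ref{it:ac}, every characteristic function can be approximated by those of finite unions of sets from a countable base, whence \ref{it:sep} follows. For \ref{it:VC}, write $g=\sum_ka_k\chi_{E_k}$ with $0<a_k<\infty$ and Borel sets $E_k$. Choose open $U_k\supset E_k$ with $a_k\|\chi_{U_k\setminus E_k}\|_X\le(2c)^{-k}\eps$, and let $g'=\sum_ka_k\chi_{U_k}$.
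\end{proof}

Let now $d$ be a compatible metric. Curves are non-constant, rectifiable and parametrized by arc length.

\begin{df}
A Borel function $g\ge0$ is an \emph{upper gradient} of $u:\Pcal\to[-\infty,\infty]$ if
\begin{equation}
\label{eq:ug}
  |u(\gamma(0))-u(\gamma(l))|\le\int_\gamma g\,ds
\end{equation}
for every curve $\gamma:[0,l]\to\Pcal$, where the left-hand side is $\infty$ if one of its terms is infinite. A property holds for \emph{$X$-a.e.\ curve} if there is a Borel $\rho\in X_+$ such that it holds whenever $\int_\gamma\rho\,ds<\infty$. A measurable $g\ge0$ is an \emph{$X$-weak upper gradient} of $u$ if \eqref{eq:ug} holds for $X$-a.e.\ curve.
\end{df}

The Newtonian space $N^{1,p}(\Pcal,d,\nu)$ consists of the functions in $L^p(\nu)$ that have an upper gradient in $L^p(\nu)$. We will use the following facts from \cite[Lemmata 3.6, 3.10, 3.11 and 5.1, Proposition~3.13 and Theorem~4.6]{Mal}.

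\begin{pro}
\label{pro:wug}
Countable unions of exceptional curve families are exceptional, and the following hold.
\begin{enumerate}
\item\label{it:approx} An $X$-weak upper gradient $g\in X$ of $u$ remains one if it is changed on a null set. It is a limit in $X$ of upper gradients of $u$.
\item\label{it:fug} If $e_n\to0$ in $X$, then $\int_\gamma|e_n|\,ds\to0$ for $X$-a.e.\ curve, along a subsequence independent of $\gamma$.
\item\label{it:inf} Let $u$ be finite a.e. If $X$-a.e.\ curve either satisfies \eqref{eq:ug} or has both end points in $\{|u|=\infty\}$, then $g$ is an $X$-weak upper gradient of $u$.
\item If a measurable function $u$ has an upper gradient in $X$, then among its $X$-weak upper gradients in $X$ there is one, denoted by $g_u$, that is minimal a.e.
\end{enumerate}
\end{pro}

\begin{lem}
\label{lem:closed}
Let $g_n\in X$ be an $X$-weak upper gradient of a real-valued function $u_n$. Suppose that $u_n\to u$ a.e., where $u$ is finite a.e., and that $\|(g_n-g)^+\|_X\to0$, where $g\in X_+$. Then $g$ is an $X$-weak upper gradient of a function equal to $u$ a.e. If $u_n\to u$ everywhere, this function can be taken to be $u$.
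\end{lem}
\begin{proof}
By Proposition~\ref{pro:wug}\,\ref{it:fug}, we can pass to a subsequence such that
\[
  \limsup_{n\to\infty}|u_n(\gamma(0))-u_n(\gamma(l))|\le\int_\gamma g\,ds<\infty
\]
for $X$-a.e.\ curve. Proposition~\ref{pro:wug}\,\ref{it:inf} then applies to $\limsup_nu_n$.
\end{proof}

\section{Local gradients}
\label{sec:local}
Let $\Acal\subset C(\Pcal)$ be a linear space that contains the constants, separates points, and is closed under pointwise maxima. The following axioms are a variant of those in \cite{GolTro}.

\begin{df}
A \emph{local gradient} $D$ assigns to each $u\in\Acal$ a function $|Du|\in X_+$ so that, for all $u,v\in\Acal$ and $a,b\in\Rbb$,
\begin{enumerate}
\item[(G1)] $|D(au+bv)|\le|a|\,|Du|+|b|\,|Dv|$ a.e.;
\item[(G2)] $|Du|=0$ a.e.\ on $\{u=a\}$.
\end{enumerate}
It is \emph{quadratic} if, moreover, $|D(u+v)|^2+|D(u-v)|^2=2|Du|^2+2|Dv|^2$ a.e.
\end{df}

The two axioms imply that
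\begin{equation}
\label{eq:local}
  |Du|=|Dv|\quad\text{a.e.\ on every set where $u-v$ is constant.}
\end{equation}
In particular, the gradients of $\max\{u,v\}$ and $\min\{u,v\}$ are at most $\max\{|Du|,|Dv|\}$, and truncation does not increase the gradient.

We will use Stone's lattice theorem \cite{Sto}. It says that a continuous function lies in the uniform closure of a sublattice of $C(\Pcal)$ if it can be approximated from the sublattice at every pair of points. Hence $\Acal$ is dense in $C(\Pcal)$. By truncation, whenever $K$ is compact and $U\supset K$ is open, there is $\eta\in\Acal$ with $\chi_K\le\eta\le\chi_U$.

\begin{df}
Let $u$ be measurable and finite a.e. A function $G\in X_+$ is a \emph{relaxed gradient} of $u$ if there are $u_n\in\Acal$ such that $u_n\to u$ in measure and $\|(|Du_n|-G)^+\|_X\to0$. The local gradient is \emph{closed} if $|Du|\le G$ a.e.\ whenever $G$ is a relaxed gradient of $u\in\Acal$.
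\end{df}

A diagonal argument shows that relaxed gradients are stable under limits. That is, if $G_n$ is a relaxed gradient of $u_n$, if $u_n\to u$ in measure and if $\|(G_n-G)^+\|_X\to0$ with $G\in X_+$, then $G$ is a relaxed gradient of $u$.

\begin{exa}
\label{exa:newton}
Let $d$ be a compatible metric, $w$ a weight, and $\Acal$ the space of Lipschitz functions. Put $|Du|=wg_u$, where $g_u$ is taken with respect to $X_w$. Then (G1) is clear. Axiom (G2) holds because $(u\circ\gamma)'=0$ a.e.\ on each level set of $u\circ\gamma$. This gradient is closed by Lemma~\ref{lem:closed}, since two Newtonian functions that agree a.e.\ have the same weak upper gradients \cite[Lemma~3.12 and Proposition~3.14]{Mal}.
\end{exa}

Our aim is to show that there are no other closed examples, apart from the choice of the domain $\Acal$. Fix a local gradient $D$. For a weight $w$, define the \emph{intrinsic distance}
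\[
  d_w(x,y)=\sup\{f(x)-f(y):f\in\Acal,\ |Df|\le w\text{ a.e.}\}\in[0,\infty].
\]

\begin{df}
A compatible metric $d$ and a weight $w$ \emph{realize} $D$ if
\begin{enumerate}
\item[(R1)] $d\le d_w$;
\item[(R2)] $|Du|/w$ is an $X_w$-weak upper gradient of $u$ with respect to $d$ for every $u\in\Acal$.
\end{enumerate}
\end{df}

The first condition says that the metric is not too large, and the second that it is not too small. The next two lemmata use only the first one.

\begin{lem}
\label{lem:rho}
Let $d\le d_w$ be a compatible metric, $z\in\Pcal$ and $t>0$. Then there is a non-negative $\rho_z\in\Acal$ with $|D\rho_z|\le w$ and $d(\cdot,z)-t\le\rho_z\le d(\cdot,z)$.
\end{lem}
\begin{proof}
The set $\{f\in\Acal:|Df|\le w\}$ is a convex symmetric lattice, invariant under addition of constants. Since $|d(x,z)-d(y,z)|\le d_w(x,y)$, it approximates $d(\cdot,z)$ at every pair of points. By Stone's theorem, it contains some $f$ with $|f-d(\cdot,z)|\le t/2$. Take $\rho_z=(f-t/2)^+$.
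\end{proof}

\begin{lem}
\label{lem:cones}
Let $d\le d_w$ be a compatible metric, let $v$ and $h\ge0$ be continuous, and let $r>0$. Suppose that
\[
  |v(x)-v(y)|\le\max\{h(x),h(y)\}\,d(x,y)\quad\text{whenever }d(x,y)\le r.
\]
Then $wh$ is a relaxed gradient of $v$.
\end{lem}
\begin{proof}
Let $0<\tau<1$ and choose $0<s\le r$ so that $|h(x)-h(y)|\le\tau$ when $d(x,y)\le s$. Put $H=\max h+2$ and $\Lambda=4(\osc v+s)/s$. Let $0<t<\tau s/(6H)$, let $N$ be a finite $t$-net in $\Pcal$, and take $\rho_z$ from Lemma~\ref{lem:rho}. Define
\[
  \psi_z=v(z)+(h(z)+2\tau)\rho_z+\Lambda(\rho_z-s/2)^+,\qquad\psi=\min_{z\in N}\psi_z\in\Acal .
\]
Choosing $z\in N$ within distance $t$ of $x$ shows that $\psi(x)\le v(x)+2Ht$. On the other hand,
\[
  \psi_z(x)\ge
  \begin{cases}
    v(x)+\tau d(x,z)-Ht&\text{if }d(x,z)\le s,\\
    v(x)+s&\text{if }d(x,z)>s.
  \end{cases}
\]
Hence $|\psi-v|\le2Ht$, and $\psi(x)=\psi_z(x)$ implies $d(x,z)\le3Ht/\tau<s/2$. The last term of $\psi_z$ therefore vanishes on the set where $\psi=\psi_z$. By \eqref{eq:local},
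\[
  |D\psi|\le(h(z)+2\tau)w\le(h+3\tau)w
\]
a.e.\ on this set. It remains to let $\tau$ and $t$ tend to zero.
\end{proof}

We can now identify the relaxed gradients. The argument with discrete paths below is that of Eriksson-Bique \cite{Eri}.

\begin{pro}
\label{pro:identify}
Suppose that $d$ and $w$ realize $D$.
\begin{enumerate}
\item\label{it:iff} Let $u$ be measurable and finite a.e., and let $G\in X_+$. Then $G$ is a relaxed gradient of $u$ if and only if $G/w$ is an $X_w$-weak upper gradient of a function equal to $u$ a.e.
\item\label{it:eq} If $D$ is closed, then $|Du|=wg_u$ a.e.\ for every $u\in\Acal$, where $g_u$ is the minimal $X_w$-weak upper gradient.
\end{enumerate}
\end{pro}
\begin{proof}
The ``only if'' part of \ref{it:iff} follows from (R2) and Lemma~\ref{lem:closed}, after passing to a subsequence that converges a.e.

Conversely, suppose that $g=G/w$ is an $X_w$-weak upper gradient of $u$. Since relaxed gradients are stable under limits, Proposition~\ref{pro:wug}\,\ref{it:approx} and Lemma~\ref{lem:X}\,\ref{it:VC} allow us to assume that $g$ is a lower semicontinuous upper gradient with $g\ge\delta>0$. By truncating $u$ and adding a constant, we may also assume that $0\le u\le M$.

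Let $K$ be a non-empty compact set such that $u|_K$ is continuous. Choose continuous functions $h_n\ge\delta$ increasing to $g$, and set
\[
  v_n(x)=\min\Bigl\{M,\ \inf\Bigl(u(x_0)+\sum_{k=1}^mh_n(x_k)\,d(x_{k-1},x_k)\Bigr)\Bigr\}.
\]
The infimum is over all chains with $m\ge0$, $x_0\in K$, $x_m=x$ and $d(x_{k-1},x_k)\le1/n$. Appending a point to a chain shows that $v_n(y)\le v_n(x)+h_n(y)d(x,y)$ if $d(x,y)\le1/n$. By Lemma~\ref{lem:cones}, $wh_n$ is a relaxed gradient of $v_n$, and hence so is $wg$.

We claim that $v_n\to u$ on $K$. Clearly, $v_n\le u$ on $K$. Suppose that there are $x\in K$ and $\tau>0$ such that, for infinitely many $n$, some chain ending at $x$ has cost at most $u(x)-\tau$. Its length $l_n$ is at most $M/\delta$. Put $t_k=\sum_{j\le k}d(x_{j-1},x_j)$ and define $\gamma_n:[0,M/\delta]\to\Pcal$ by
\[
  \gamma_n(0)=x_0,\qquad\gamma_n=x_k\text{ on }(t_{k-1},t_k],\qquad\gamma_n=x\text{ on }(l_n,M/\delta].
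\]
Then $d(\gamma_n(s),\gamma_n(t))\le|s-t|+1/n$. By the Arzel\`a--Ascoli argument, along a subsequence, $l_n\to l$ and $\gamma_n$ converges uniformly to a $1$-Lipschitz path $\gamma$ with $\gamma(0)\in K$ and $\gamma(l)=x$. For $n\ge j$,
\[
  u(\gamma_n(0))+\int_0^{l_n}h_j(\gamma_n(t))\,dt\le u(x)-\tau .
\]
Letting $n\to\infty$ and then $j\to\infty$ gives $u(\gamma(0))+\int_0^lg(\gamma(t))\,dt\le u(x)-\tau$. This is impossible if $\gamma$ is constant, and it contradicts \eqref{eq:ug} otherwise. The claim follows.

By Lusin's theorem, $\mu(\Pcal\setminus K)$ can be made arbitrarily small. Thus $u$ is a limit in measure of functions with relaxed gradient $wg$, which proves \ref{it:iff}.

Finally, let $u\in\Acal$. Then $wg_u\le|Du|$ by (R2), while $wg_u$ is a relaxed gradient of $u$ by \ref{it:iff}. This proves \ref{it:eq}.
\end{proof}

\section{Realization of local gradients}
\label{sec:main}
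In this section, we construct a metric and a weight that realize $D$. The metric will be pulled back from a sequence space $V$. We take $V=\ell^2$ if $D$ is quadratic and $V=c_0$ otherwise. The norm of $V$ is denoted by $|\cdot|_V$ and the dual norm by $|\cdot|_*$. Thus $|\cdot|_*$ is the $\ell^2$-norm in the first case and the $\ell^1$-norm in the second.

We say that $F=(f_1,\dots,f_n)\in\Acal^n$ is \emph{$w$-short} if
\[
  |D(a\cdot F)|\le|a|_*\,w\quad\text{a.e., for every }a\in\Rbb^n.
\]
We will add a coordinate to a short map so that a given function becomes piecewise affine in the coordinates, with nearly the right slope. At a single point, this is a matter of linear algebra.

\begin{lem}
\label{lem:linear}
Let $q$ be a seminorm on $\Rbb^n\times\Rbb$ with $q(a,0)\le|a|_*$ for all $a$. If $V=\ell^2$, suppose that $q$ satisfies the parallelogram law. Then, for every $\tau>0$, there are $b\in\Qbb^n$ and a rational $\lambda>0$ such that
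\begin{equation}
\label{eq:linear}
  q(a-t\lambda b,t\lambda)\le(1+\tau)|(a,t)|_*\ \text{ for all }(a,t),\qquad|(b,1/\lambda)|_*\le q(0,1)+\tau .
\end{equation}
\end{lem}
\begin{proof}
If $V=c_0$, take $b=0$ and $q(0,1)<1/\lambda<q(0,1)+\tau$.

If $V=\ell^2$, let $H=\Rbb^{n+1}/\ker q$, which is a Euclidean space. Let $Ta$ and $\xi$ be the classes of $(a,0)$ and $(0,1)$ in $H$. Since $\|T\|\le1$, the operator $R=I-TT^*$ is positive semidefinite. Put
\[
  b=T^*\xi,\qquad\lambda^{-2}=\langle R\xi,\xi\rangle+\tau^2/4 .
\]
Then $|b|^2+\lambda^{-2}=|\xi|^2+\tau^2/4$. The class of $(a-t\lambda b,t\lambda)$ is $S(a,t)=Ta+t\lambda R\xi$. The Cauchy--Schwarz inequality for the form $\langle R\,\cdot,\cdot\rangle$ yields
\[
  |S^*\zeta|^2=|T^*\zeta|^2+\lambda^2\langle R\xi,\zeta\rangle^2\le|T^*\zeta|^2+\langle R\zeta,\zeta\rangle=|\zeta|^2,\qquad\zeta\in H .
\]
Hence $\|S\|\le1$. Both inequalities in \eqref{eq:linear} hold with room to spare, so they persist for nearby rational $b$ and $\lambda$.
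\end{proof}

The numbers $b$ and $\lambda$ vary from point to point, and the corresponding functions $\lambda(u-b\cdot F)$ have to be glued together. Folding makes them uniformly small, so that the gluing costs almost nothing.

\begin{lem}
\label{lem:fold}
Let $F\in\Acal^n$ be $w$-short, let $u\in\Acal$ and $\eps>0$, and fix a Borel representative of $|Du|$. Then there are $f\in\Acal$, a weight $w'\ge w$, and a finite family $\Kcal$ of compact sets with union $K$ such that
\begin{enumerate}
\item\label{it:small} $\|f\|_\infty\le\eps$, $\|w'-w\|_X\le\eps$ and $\mu(\Pcal\setminus K)\le\eps$;
\item\label{it:short} $(F,f)$ is $w'$-short;
\item\label{it:affine} for each $C\in\Kcal$, there is $a\in\Rbb^{n+1}$ such that $u-a\cdot(F,f)$ is constant on $C$ and $|a|_*\le|Du|/w+\eps$ everywhere on $C$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\tau>0$ with $c\tau(\|w\|_X+1)\le\eps$. For rational $(a,t)$, put
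\[
  q_x(a,t)=|D(a\cdot F+tu)|(x)/w(x).
\]
For $x$ outside a null set, $q_x$ extends to a seminorm that satisfies the hypotheses of Lemma~\ref{lem:linear}. By (G1), the displayed formula then holds a.e.\ for each real $(a,t)$ as well.

For each rational pair $(b,\lambda)$, the set of points $x$ where $q_x$ satisfies \eqref{eq:linear} is measurable. These countably many sets cover almost all of $\Pcal$. We can therefore find disjoint compact sets $K_1,\dots,K_m$, whose union $K$ satisfies $\mu(\Pcal\setminus K)\le\eps$, and pairs $(b_j,\lambda_j)$ that satisfy \eqref{eq:linear} throughout $K_j$. With $v_j=\lambda_j(u-b_j\cdot F)$, this means that
\begin{alignat}{2}
\label{eq:vj}
  |D(a\cdot F+tv_j)|&\le(1+\tau)|(a,t)|_*\,w&\quad&\text{a.e.\ on }K_j,\text{ for every }(a,t),\\
\label{eq:bj}
  |(b_j,1/\lambda_j)|_*&\le|Du|/w+\tau&&\text{everywhere on }K_j .
\end{alignat}

By Lemma~\ref{lem:X}\,\ref{it:ac}, there are disjoint open sets $U_j\supset K_j$ such that
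\[
  \Bigl\|\sum_j|Dv_j|\chi_{U_j\setminus K_j}\Bigr\|_X\le\frac{\tau}{2c}.
\]
Take $\eta_j\in\Acal$ with $\chi_{K_j}\le\eta_j\le\chi_{U_j}$, and then $0<\delta\le\eps$ so small that $\delta\|\sum_j|D\eta_j|\|_X\le\tau/(2c)$. Let $\sigma(t)=\dist(t,2\delta\Zbb)$ and
\[
  f=\sum_{j=1}^m\min\{\sigma\circ v_j,\ \delta\eta_j\}.
\]
As $\sigma$ is piecewise linear and $v_j$ is bounded, we have $f\in\Acal$. Moreover, $0\le f\le\delta$, and $f=0$ outside $\bigcup_jU_j$. By \eqref{eq:local}, $|Df|\le|Dv_j|+\delta|D\eta_j|$ a.e.\ on $U_j$. Consequently, $\||Df|\chi_{\Pcal\setminus K}\|_X\le\tau$, and the weight
\[
  w'=(1+\tau)w+|Df|\chi_{\Pcal\setminus K}
\]
satisfies \ref{it:small}.

Let $\Kcal$ consist of the non-empty sets $K_j\cap\{k\delta\le v_j\le(k+1)\delta\}$, $k\in\Zbb$. On each of them, $f=\pm v_j+\text{const}$. Thus \ref{it:affine} holds with $a=(b_j,\pm1/\lambda_j)$ by \eqref{eq:bj}. The inequality required in \ref{it:short} follows on $K$ from \eqref{eq:local} and \eqref{eq:vj}. Outside $K$, we have
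\[
  |D(a\cdot F+tf)|\le|a|_*w+|t|\,|Df|\le|(a,t)|_*\,w'.\qedhere
\]
\end{proof}

We now iterate. The map $\Rcal$ in the next statement is needed only in Section~\ref{sec:PI}. Elsewhere it is the identity.

\begin{pro}
\label{pro:construct}
Let $0<\eps\le1$, and let $\Rcal:X_+\to X_+$ satisfy $e\le\Rcal e$ and $\|\Rcal e\|_X\le2\|e\|_X$. Then there are a continuous injection $\Phi:\Pcal\to V$ and a weight $w$ with $\|w-1\|_X\le\eps$ such that
\[
  d(x,y)=|\Phi(x)-\Phi(y)|_V
\]
and $w$ realize $D$. Moreover, $w=1+\sum_{i=1}^\infty\Rcal e_i$ a.e.\ for some $e_i\in X_+$.
\end{pro}
\begin{proof}
The space $C(\Pcal)\times X$ is metrizable and separable. Hence there is a countable set $\Acal_0\subset\Acal$ such that the pairs $(u,|Du|)$ with $u\in\Acal_0$ are dense among those with $u\in\Acal$. In particular, $\Acal_0$ separates points. Fix Borel representatives of $|Du|$ for $u\in\Acal_0$. Let $u_1,u_2,\dots$ list every element of $\Acal_0$ infinitely often, and put $\eps_i=\eps(2c)^{-i}/(4c)$.

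Start with $F_0=(0)$ and $w_0=1$. Given a $w_{i-1}$-short map $F_{i-1}$, apply Lemma~\ref{lem:fold} with $u_i$ and $\eps_i$ to obtain $f$, $w'$ and a family $\Kcal_i$ with union $K_i$. Choose $\delta_i>0$ so that $\delta_i\|u_i\|_\infty$ and $\delta_i\||Du_i|\|_X$ are at most $\eps_i$. Define
\[
  F_i=(F_{i-1},f,\delta_iu_i),\qquad e_i=w'-w_{i-1}+\delta_i|Du_i|,\qquad w_i=w_{i-1}+\Rcal e_i,
\]
using a finite Borel representative of $\Rcal e_i$. Then $F_i$ is $w_i$-short and $\|\Rcal e_i\|_X\le\eps(2c)^{-i}$. It follows that $w=\lim_iw_i$ satisfies $\|w-1\|_X\le\eps$. We redefine $w$ to be $1$ on the null set $N_0$ where this limit is infinite.

Let $\Phi$ be the sequence of all the coordinates of the maps $F_i$. Their uniform norms are summable, so $\Phi:\Pcal\to V$ is continuous. Every $u\in\Acal_0$ is a multiple of a coordinate. Therefore $\Phi$ is injective, $d$ is a compatible metric, and every $u\in\Acal_0$ is $d$-Lipschitz. If $a$ is finitely supported and $|a|_*\le1$, then $|D(a\cdot\Phi)|\le w$ a.e. Taking the supremum over such $a$ gives (R1).

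To prove (R2), let $N$ be the union of $N_0$ and the set of points that lie outside $K_i$ for infinitely many $i$. This is a Borel null set since $\sum_i\eps_i<\infty$. Let $u\in\Acal_0$ and let $\gamma$ be a curve in $(\Pcal,d)$, so that $u\circ\gamma$ is Lipschitz. Suppose that $u_i=u$ and $C\in\Kcal_i$. By Lemma~\ref{lem:fold}\,\ref{it:affine}, $u\circ\gamma$ agrees on $\gamma^{-1}(C)$ with the $|a|_*$-Lipschitz function $a\cdot(\Phi\circ\gamma)+\text{const}$. The derivatives of these two functions agree a.e.\ on that set. Hence
\[
  |(u\circ\gamma)'|\le\frac{|Du|}{w_{i-1}}\circ\gamma+\eps_i\quad\text{a.e.\ on }\gamma^{-1}(K_i).
\]
Letting $i\to\infty$ through the indices with $u_i=u$, we obtain $|(u\circ\gamma)'|\le(|Du|/w)\circ\gamma$ a.e.\ outside $\gamma^{-1}(N)$. Thus $|Du|/w+\infty\chi_N$ is an upper gradient of $u$. By Proposition~\ref{pro:wug}\,\ref{it:approx}, (R2) holds for $u\in\Acal_0$. It extends to all $u\in\Acal$ by the choice of $\Acal_0$ and Lemma~\ref{lem:closed}.
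\end{proof}

The main theorem is now at hand.

\begin{thm}
\label{thm:main}
Let $\Pcal$ be a compact metrizable space with a finite measure $\mu$ of full support. Let $X$ be a quasi-Banach function lattice that contains the constants and has absolutely continuous quasi-norm. For every local gradient $D$ and every $\eps>0$, there are a compatible metric $d$ and a weight $w$ with $\|w-1\|_X\le\eps$ such that the following hold.
\begin{enumerate}
\item\label{it:main-a} Let $u$ be measurable and finite a.e. Then $G\in X_+$ is a relaxed gradient of $u$ if and only if $G/w$ is an $X_w$-weak upper gradient, with respect to $d$, of a function equal to $u$ a.e.
\item\label{it:main-b} If $D$ is closed, then $|Du|=wg_u$ a.e.\ for every $u\in\Acal$, where $g_u$ is the minimal $X_w$-weak upper gradient with respect to $d$.
\item If $D$ is quadratic, then $(\Pcal,d)$ is isometric to a subset of $\ell^2$.
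\end{enumerate}
\end{thm}
\begin{proof}
Combine Proposition~\ref{pro:construct}, where $\Rcal$ is the identity, with Proposition~\ref{pro:identify}.
\end{proof}

\begin{rem}
The reasoning in Example~\ref{exa:newton} shows that (G1), (G2) and closedness are all necessary for the formula in \ref{it:main-b}. No convexity, reflexivity or separability of the associated Sobolev space has been assumed. Example~\ref{exa:unbounded} below shows that the weight cannot be omitted, and that the theorem fails for $X=L^\infty$.
\end{rem}

The metric $d$ depends on many choices. It can be replaced by the intrinsic distance whenever the latter is continuous. The proof that this distance is geodesic follows the one for Dirichlet forms, cf.\ Stollmann \cite{Stol}.

\begin{cor}
\label{cor:geodesic}
Suppose that $d$ and $w$ realize $D$ and that $d_w$ is finite and continuous on $\Pcal\times\Pcal$. Then $d_w$ is a geodesic metric, and $d_w$ and $w$ realize $D$.
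\end{cor}
\begin{proof}
As $d_w\ge d$, it is a compatible metric. Every $d_w$-rectifiable curve is $d$-rectifiable, and path integrals only increase when $d$ is replaced by $d_w$. Hence (R2) is preserved, while (R1) is trivial.

Suppose that $a,b>0$ and that the open $d_w$-balls $B(x,a)$ and $B(y,b)$ are disjoint. Let $0<t<\min\{a,b\}$ and take $\rho_x$ and $\rho_y$ from Lemma~\ref{lem:rho}, applied to $d_w$. The two terms of
\[
  f=(a-t-\rho_x)^+-(b-t-\rho_y)^+
\]
vanish outside the respective balls, so $|Df|\le w$. Thus $d_w(x,y)\ge f(x)-f(y)=a+b-2t$, and hence $d_w(x,y)\ge a+b$. It follows that any two points have approximate midpoints. A compact metric space with this property is geodesic.
\end{proof}

\section{Dirichlet forms and $p$-energies}
\label{sec:energy}
In this section, $Z$ is a locally compact separable metrizable space with a Radon measure $m$ of full support, and $1<p<\infty$.

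\begin{df}
A \emph{local $p$-energy} consists of a subspace $\Fcal\subset L^p(m)$ and finite Borel measures $\Gamma_u$, $u\in\Fcal$, with the following properties.
\begin{enumerate}
\item[(E1)] For each Borel set $A$, the map $u\mapsto\Gamma_u(A)^{1/p}$ is a seminorm. The space $\Fcal$ is a reflexive Banach space with the norm $\|u\|_{L^p(m)}+\Gamma_u(Z)^{1/p}$.
\item[(E2)] The core $\Ccal=\Fcal\cap C_c(Z)$ is uniformly dense in $C_c(Z)$, and $\min\{u,t\}\in\Ccal$ for $u\in\Ccal$ and $t\ge0$.
\item[(E3)] $\Gamma_u(\{u=t\})=0$ for $u\in\Ccal$ and $t\in\Rbb$.
\end{enumerate}
A finite Borel measure $\mu$ is \emph{dominant} if $m\ll\mu$ and $\Gamma_u\ll\mu$ for all $u\in\Fcal$.
\end{df}

Dominant measures always exist. Indeed, $\Fcal$ is reflexive and embeds injectively into the separable space $L^p(m)$, so it is separable. If $\{u_k\}$ is dense in $\Fcal$, we may take $\mu=\varphi m+\sum_ka_k\Gamma_{u_k}$ with a positive $\varphi\in L^1(m)$ and sufficiently small $a_k>0$.

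\begin{thm}
\label{thm:energy}
Let $(\Fcal,\Gamma)$ be a local $p$-energy, $\mu$ a dominant measure and $\eps>0$. Then there are a metric $d$ that induces the topology of $Z$ and a measure $d\nu=w^p\,d\mu$, with $w\ge1$ and $\|w-1\|_{L^p(\mu)}\le\eps$, such that
\[
  \Fcal\cap C_c(Z)=N^{1,p}(Z,d,\nu)\cap C_c(Z),
\]
and $d\Gamma_u=g_u^p\,d\nu$ for every $u$ in this space. If $p=2$ and $\Gamma_{u+v}+\Gamma_{u-v}=2\Gamma_u+2\Gamma_v$ for all $u,v\in\Ccal$, then $(Z,d)$ can be taken isometric to a relatively compact subset of $\ell^2$.
\end{thm}
\begin{proof}
Let $\Pcal=Z$ if $Z$ is compact. Otherwise, let $\Pcal$ be the one-point compactification of $Z$ and put $\mu(\{\infty\})=0$. By (E2), $\Acal=\Ccal+\Rbb$ is closed under maxima and separates points. Let $X=L^p(\mu)$ and
\[
  |D(u+t)|=(d\Gamma_u/d\mu)^{1/p},\qquad u\in\Ccal,\ t\in\Rbb .
\]
This is well defined and satisfies (G2) by (E3). To obtain the pointwise triangle inequality, apply (E1) on the sets $\{|Du|\le a,\ |Dv|\le b,\ |D(u+v)|>a+b\}$ with rational $a,b\ge0$. It shows that these sets are null. Thus $D$ is a local gradient, and it is quadratic under the last hypothesis of the theorem.

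We claim that if $u\in C_c(Z)$ has a relaxed gradient $G$, then $u\in\Ccal$ and $|Du|\le G$ a.e. Let $u_n\in\Acal$ be as in the definition of $G$, chosen so that $u_n\to u$ a.e. Take $\eta\in\Ccal$ with $0\le\eta\le1$ and $\eta=1$ on $\spt u$, and let $M=\|u\|_\infty$. The functions
\[
  v_n=\max\{-M\eta,\min\{u_n,M\eta\}\}\in\Ccal
\]
converge to $u$ in $L^p(m)$ and satisfy $|Dv_n|\le|Du_n|+M|D\eta|$. They are therefore bounded in $\Fcal$. By reflexivity, $u\in\Fcal$ and $v_n\to u$ weakly. Let $A\subset\spt u$ be a Borel set. Since $|D\eta|=0$ a.e.\ on $A$ and continuous seminorms are weakly lower semicontinuous,
\[
  \Gamma_u(A)\le\liminf_{n\to\infty}\Gamma_{v_n}(A)\le\int_AG^p\,d\mu .
\]
As $|Du|=0$ a.e.\ outside $\spt u$, the claim follows.

Let $d$ and $w$ realize $D$, as in Proposition~\ref{pro:construct}. A function $u\in C_c(Z)$ vanishes near $\infty$. Splitting a curve at its first and last visits to $\infty$ shows that it does not matter whether upper gradients of $u$ are taken in $Z$ or in $\Pcal$. If $u\in\Ccal$, then $u\in N^{1,p}(Z,d,\nu)$ and $wg_u\le|Du|$ by (R2). If $u\in N^{1,p}(Z,d,\nu)\cap C_c(Z)$, then $wg_u$ is a relaxed gradient of $u$ by Proposition~\ref{pro:identify}. The claim gives $u\in\Ccal$ and $|Du|\le wg_u$.
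\end{proof}

A strongly local regular Dirichlet form $(\Ecal,\Fcal)$ is a local $2$-energy, with the energy measures normalized by $\Gamma_u(Z)=\Ecal(u,u)$. Here (E1) and (E2) are standard, and (E3) holds because the image of $\Gamma_u$ under $u$ is absolutely continuous, see Chen and Fukushima \cite[Theorem~4.3.8]{CheFuk}. The dominant measure constructed above charges no set of capacity zero. Replacing $m$ by $\nu$ is thus a time change of the associated diffusion.

\begin{cor}
\label{cor:dirichlet}
For every strongly local regular Dirichlet form $(\Ecal,\Fcal)$ on $L^2(Z,m)$, there are a topological embedding of $Z$ into $\ell^2$ and a finite measure $\nu$ such that, with the metric of $\ell^2$,
\[
  \Ecal(u,u)=\int_Zg_u^2\,d\nu\quad\text{for all }u\in\Fcal\cap C_c(Z)=N^{1,2}(Z,\nu)\cap C_c(Z).
\]
If $m$ is finite and dominant, then $\nu$ can be chosen arbitrarily close to $m$ in total variation.
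\end{cor}

\begin{exa}
\label{exa:carpet}
The self-similar $p$-energies on the planar Sierpi\'nski carpet are local $p$-energies for all $1<p<\infty$, by Murugan and Shimizu \cite[Theorems~1.1 and~1.2]{MurShi}. Each of them is therefore the Newtonian energy of a metric measure space homeomorphic to the carpet.

The Dirichlet form of Brownian motion on this carpet satisfies $|u(x)-u(y)|^2\le C|x-y|^\alpha\Ecal(u,u)$ for some $\alpha>0$, see \cite{BarBas}. Hence $d_w$ is continuous. The proof of Theorem~\ref{thm:energy} works for any metric and weight that realize $D$, so Corollary~\ref{cor:geodesic} lets us take the geodesic metric
\[
  d(x,y)=\sup\{u(x)-u(y):\Gamma_u\le\nu\}.
\]
After the time change, the diffusion is thus determined by its intrinsic metric and its measure.
\end{exa}

\begin{rem}
Results on general Newtonian spaces now apply to local $p$-energies. For instance, let $Z$ be compact and let $E$ and $F$ be disjoint non-empty compact sets. Eriksson-Bique and Poggi-Corradini \cite{EriPog} proved that the $p$-modulus of the curves joining $E$ to $F$ equals the condenser capacity computed with continuous functions. So the capacity
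\[
  \inf\{\Gamma_u(Z):u\in\Ccal,\ u|_E=0,\ u|_F=1\}
\]
of any local $p$-energy is the $p$-modulus of this curve family in $(Z,d,\nu)$.

No doubling property or Poincar\'e inequality is claimed for $(Z,d,\nu)$. Kajino and Murugan \cite{KajMur} found self-similar diffusions for which no time change and quasisymmetric change of metric yield Gaussian heat kernel bounds.
\end{rem}

\section{Spaces with a Poincar\'e inequality}
\label{sec:PI}
In this section, $1<p<\infty$ and $\Pcal$ is given with a compatible metric $d_0$, whose balls are denoted by $B_0(x,r)$. We assume that $\mu$ is doubling and that $(\Pcal,d_0,\mu)$ supports a $p$-Poincar\'e inequality. By Haj\l asz and Koskela \cite[Theorem~5.1]{HajKos}, the latter can be written as
\begin{equation}
\label{eq:PI}
  \Bigl(\fint_{B_0(x,r)}|u-u_{B_0(x,r)}|^p\,d\mu\Bigr)^{1/p}\le Cr\Bigl(\fint_{B_0(x,\lambda r)}(g_u^0)^p\,d\mu\Bigr)^{1/p}.
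\end{equation}
Here $g_u^0$ is the minimal $L^p(\mu)$-weak upper gradient with respect to $d_0$, and $u_B$ is the $\mu$-mean of $u$ over $B$.

We use two further known facts about compact spaces with a doubling measure. If a $p$-Poincar\'e inequality holds, then $N^{1,p}$ is reflexive (Cheeger \cite{Che}). It suffices to verify such an inequality for Lipschitz functions and their continuous upper gradients (Keith \cite[Theorem~2]{Kei}).

The deformation of the metric by a Muckenhoupt weight in the next proof is in the spirit of David and Semmes \cite{DavSem}.

\begin{thm}
\label{thm:PI}
Let $\Acal$ be the space of $d_0$-Lipschitz functions, and let $D$ be a local gradient on $\Acal$ such that $L^{-1}g_u^0\le|Du|\le Lg_u^0$ a.e.\ for some $L\ge1$. Then there are a geodesic metric $d$ and a measure $d\nu=w^p\,d\mu$, with $w\ge1$, such that the following hold.
\begin{enumerate}
\item\label{it:PI-a} The space $\Acal$ is dense in $N^{1,p}(\Pcal,d,\nu)$, and $g_u^p\,d\nu=|Du|^p\,d\mu$ for $u\in\Acal$.
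\item\label{it:PI-b} The metric $d$ is quasisymmetric to $d_0$. More precisely, for distinct $x,y,z$,
\[
  \frac{d(x,y)}{d(x,z)}\le C\max\{t,t^{1/2}\},\quad\text{where }t=\frac{d_0(x,y)}{d_0(x,z)}.
\]
\item\label{it:PI-c} The measure $\nu$ is doubling with respect to $d$, and $(\Pcal,d,\nu)$ supports a $p$-Poincar\'e inequality. If $\mu$ is Ahlfors $p$-regular for $d_0$, then so is $\nu$ for $d$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose $Q>0$ such that $\mu(B_0(x,R))\le C(R/r)^Q\mu(B_0(x,r))$ for $r\le R$. Let $p'=p/(p-1)$ and $s=\max\{2Q,pp'\}$. Put $M_se=(M(e^s))^{1/s}$, where $M$ is the non-centered maximal operator for $d_0$. The operator $M_s$ is countably subadditive and is bounded on $L^{2s}(\mu)$ by some $A\ge1$. Following Rubio de Francia \cite{Rub}, let
\[
  \Rcal e=\sum_{k=0}^\infty(2A)^{-k}M_s^ke,\quad\text{so that}\quad M_s\Rcal e\le2A\,\Rcal e .
\]
Proposition~\ref{pro:construct} with $X=L^{2s}(\mu)$ gives a metric and a weight $w$ that realize $D$, with $M_sw\le2Aw$ a.e. Since $L^{2s}(\mu)\subset L^p(\mu)$, they realize $D$ for $X=L^p(\mu)$ as well. We use this lattice from now on.

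Set
\[
  \omega(x,r)=\Bigl(\fint_{B_0(x,r)}w^s\,d\mu\Bigr)^{1/s},\qquad\psi(x,r)=r\,\omega(x,r).
\]
The bound on $M_sw$ means that $\omega(x,r)\approx\essinf_{B_0(x,r)}w$. Together with $Q/s\le1/2$, it gives
\begin{equation}
\label{eq:psi}
  \frac1C\,\frac rR\le\frac{\psi(x,r)}{\psi(x,R)}\le C\Bigl(\frac rR\Bigr)^{1/2},\qquad0<r\le R .
\end{equation}
We claim that
\begin{equation}
\label{eq:dw}
  d_w(x,y)\approx\psi(x,r),\quad\text{where }r=d_0(x,y)>0 .
\end{equation}
Let $f\in\Acal$ with $|Df|\le w$. Applying \eqref{eq:PI} to the balls of radii $2^{1-k}r$ around $x$ and $y$ and telescoping, we obtain
\[
  |f(x)-f(y)|\le C\sum_{k=0}^\infty\bigl(\psi(x,2^{-k}r)+\psi(y,2^{-k}r)\bigr)\le C\psi(x,r).
\]
For the opposite inequality, test $d_w$ with $f=L^{-1}(\essinf_{B_0(x,r)}w)\,(r-d_0(x,\cdot))^+$. This proves \eqref{eq:dw}.

By \eqref{eq:psi} and \eqref{eq:dw}, the distance $d=d_w$ is finite and continuous and satisfies \ref{it:PI-b}. By Corollary~\ref{cor:geodesic}, it is geodesic, and $d$ and $w$ realize $D$.

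Given $x$ and $R>0$, we can use \eqref{eq:psi} to find $r$ with $\psi(x,r)\approx R$. Then the $d$-balls satisfy
\begin{equation}
\label{eq:balls}
  B_0(x,\kappa r/C)\subset B(x,\kappa R)\subset B_0(x,C\kappa^2r)\quad\text{for all }\kappa\ge1 .
\end{equation}
Moreover, $\nu(B_0(x,r))\approx\omega(x,r)^p\mu(B_0(x,r))$. These estimates show that $\nu$ is doubling for $d$. If $\mu(B_0(x,r))\approx r^p$, they also give $\nu(B(x,R))\approx R^p$.

Let $u$ be $d$-Lipschitz with a continuous upper gradient $g$. By Proposition~\ref{pro:identify}, $wg$ is a relaxed gradient of $u$. Apply \eqref{eq:PI} to the truncated approximating functions and pass to the limit. For $B=B_0(x,r)$, H\"older's inequality and $s\ge pp'$ then yield
\begin{align*}
  \fint_B|u-u_B|\,d\nu&\le C\Bigl(\fint_B|u-u_B|^p\,d\mu\Bigr)^{1/p}\le Cr\Bigl(\fint_{B_0(x,\lambda r)}(wg)^p\,d\mu\Bigr)^{1/p}\\
  &\le C\psi(x,r)\Bigl(\fint_{B_0(x,\lambda r)}g^p\,d\nu\Bigr)^{1/p}.
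\end{align*}
In view of \eqref{eq:balls} and the doubling property, this is a $p$-Poincar\'e inequality for $(\Pcal,d,\nu)$. Thus \ref{it:PI-c} holds.

Next, $D$ is closed. Indeed, let $G$ be a relaxed gradient of $u\in\Acal$. The truncated approximating functions are bounded in $N^{1,p}(\Pcal,d_0,\mu)$. By reflexivity and Mazur's lemma, they have convex combinations $v_n$ such that
\[
  \||D(u-v_n)|\|_{L^p(\mu)}\to0\quad\text{and}\quad\|(|Dv_n|-G)^+\|_{L^p(\mu)}\to0 .
\]
Hence $|Du|\le G$ a.e. The identity in \ref{it:PI-a} now follows from Proposition~\ref{pro:identify}\,\ref{it:eq}.

Finally, every bounded $u\in N^{1,p}(\Pcal,d,\nu)$ is, by Proposition~\ref{pro:identify}\,\ref{it:iff} and truncation, a limit in $L^p(\nu)$ of a sequence from $\Acal$ that is bounded in $N^{1,p}(\Pcal,d,\nu)$. This space is reflexive by \ref{it:PI-c}, so $u$ lies in the closure of $\Acal$. Bounded functions are dense, which completes the proof.
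\end{proof}

\begin{exa}
Cheeger \cite{Che} constructed a differential $du$ and a measurable inner product such that $|du|\approx g_u^0$. Theorem~\ref{thm:PI} applies to $|Du|=|du|$. Hence Cheeger's $p$-energy is the Newtonian energy of a quasisymmetrically equivalent space, on which $g_u$ is quadratic.

Similarly, let $|Du|$ be the length of $du$ in a bounded measurable conformal structure on the sphere $S^n$, $n\ge2$, and take $p=n$. Then the $n$-energy of this structure is the Newtonian energy of an Ahlfors $n$-regular geodesic metric sphere, quasisymmetric to $S^n$. This is a counterpart of the measurable Riemann mapping theorem in all dimensions, with a metric sphere as the target.
\end{exa}

The last example, which elaborates on Sturm's idea \cite{Stu}, shows that the weight may have to be unbounded even for a uniformly elliptic diagonal coefficient matrix.

\begin{exa}
\label{exa:unbounded}
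Let $\Pcal=[0,1]^2$ with Lebesgue measure, let $\Acal$ consist of the Lipschitz functions, and let $X=L^p$. Take a Borel function $k:[0,1]\to[0,\infty)$ that is essentially unbounded on every interval. Put $E=\{(x_1,x_2):k(x_1)<k(x_2)\}$ and
\[
  |Du|^2=
  \begin{cases}
    4(\partial_1u)^2+(\partial_2u)^2&\text{on }E,\\
    (\partial_1u)^2+4(\partial_2u)^2&\text{outside }E.
  \end{cases}
\]
Suppose that $d$ and $w$ satisfy \ref{it:main-a} and \ref{it:main-b} of Theorem~\ref{thm:main}, and that $W=\esssup w$ is finite.

The function $\rho=d(\cdot,z)$ has upper gradient $1$, so $w$ is its relaxed gradient. By weak compactness in $W^{1,p}$, the function $\rho$ is Lipschitz in the Euclidean metric and $|D\rho|\le W$ a.e. For a.e.\ $x_2$ and all $a<b$, it follows that
\[
  |\rho(b,x_2)-\rho(a,x_2)|\le\frac W2\bigl(b-a+|\{t:k(t)\ge k(x_2)\}|\bigr).
\]
Every point of $[0,1]$ is a limit of such values of $x_2$ along which $k(x_2)\to\infty$. Hence $|\partial_1\rho|\le W/2$ a.e., and likewise $|\partial_2\rho|\le W/2$ a.e. Therefore
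\[
  d(x,y)\le\frac W2(|x_1-y_1|+|x_2-y_2|).
\]

Testing on vertical segments shows that every upper gradient $g\in L^p$ of $u(x)=x_2$ satisfies $g\ge2/W$ a.e. By Proposition~\ref{pro:wug}\,\ref{it:approx}, so does $g_u=|Du|/w$. Since $|Du|=1$ on $E$, we obtain $w\le W/2$ a.e.\ on $E$. The function $u(x)=x_1$ gives the same bound outside $E$. Thus $W\le W/2$, which is absurd.

The same argument applies with $X=L^\infty$, where every weight is bounded. So Theorem~\ref{thm:main} fails for this lattice. The example also shows that $d$ in Theorem~\ref{thm:PI} cannot be chosen bi-Lipschitz equivalent to $d_0$, since $w=|Du|/g_u$ would then be bounded.
\end{exa}

\end{document}
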